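\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\alg}{alg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dR}{dR}
\newcommand{\ov}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\uo}{\underline{\omega}}
\newcommand{\NH}{N_{\mathrm{H}}}

\title{Torsion in the second Griffiths group of abelian varieties}
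\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14C25, Secondary: 14C30, 14K15, 14F30}

\begin{document}

\begin{abstract}
Schoen raised the question of whether the Griffiths groups of a smooth projective complex variety have finite torsion. Schreieder found counterexamples in codimension three, and the question is open in codimension two. We prove finiteness in codimension two for all abelian threefolds, for all products of elliptic curves, and for every abelian variety satisfying the Mumford--Tate conjecture and the generalized Hodge conjecture in degree three. The finite group in question can be non-zero. It is $\Z/2$ for the cube of an elliptic curve with transcendental $j$-invariant, and the torsion Ceresa class of Beauville and Schoen has order exactly $3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex variety. For $i\geq 0$, the Griffiths group $\Griff^i(X)$ is the group of homologically trivial cycles of codimension $i$ modulo algebraic equivalence. It vanishes for $i=1$, and it can have infinite rank already when $i=2$ and $X$ is an abelian threefold \cite{Nori}. Schoen \cite{Schoen92} discovered that Griffiths groups may contain torsion, and asked whether their torsion subgroups are finitely generated. Schreieder \cite{Schreieder} showed that this fails for $i=3$; see also \cite{Alexandrou}. The case which remains is the following.

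\begin{q}[Schoen]\label{question}
Is $\Griff^2(X)_{\tors}$ finite?
\end{q}

By the work of Merkurjev and Suslin \cite[\S 18]{MS}, the group $\Griff^2(X)[n]$ is finite for every $n\geq 1$. Thus Question~\ref{question} has two parts: one must rule out subgroups isomorphic to $\Q_p/\Z_p$ for \emph{every} prime $p$, and one must rule out $p$-torsion for all but finitely many $p$. Neither part is formal. Over the algebraic closure of a finite field, the second Griffiths group of an abelian threefold can contain $\Q_p/\Z_p$ \cite{Schoen95}.

If $CH_0(X)$ is supported on a surface, then $\Griff^2(X)=0$ by Bloch and Srinivas \cite{BS}. In the presence of holomorphic $3$-forms, the basic tool for bounding $p$-primary torsion is the theorem of Bloch and Esnault \cite{BE}, which requires good ordinary reduction at $p$. Schoen \cite{Schoen02} applied it to the cube of the Fermat cubic curve for $p\equiv 1\pmod 3$, and Totaro \cite{Totaro} applied it to the very general principally polarized abelian threefold for all $p$. The prismatic method of Farb, Kisin and Wolfson \cite{FKW} removes ordinarity at large primes of good reduction, and Scavia \cite{Scavia} used it to treat Schoen's example for almost all $p$. For a given abelian variety over a number field, these results leave out the small primes and the primes of bad reduction.

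\medskip

In this paper we answer Question~\ref{question} for all abelian threefolds, and we reduce it to standard conjectures for abelian varieties of any dimension. For general smooth projective varieties it remains open.

\begin{thm}\label{main}
Let $A$ be a complex abelian variety. The group $\Griff^2(A)_{\tors}$ is finite in each of the following cases:
\begin{enumerate}
\item[(a)] $A$ has dimension $3$;
\item[(b)] $A$ is isogenous to a product of elliptic curves;
\item[(c)] $A$ satisfies the Mumford--Tate conjecture, and every sub-Hodge structure of $H^3(A,\Q)$ with $h^{3,0}=0$ is supported on a divisor.
\end{enumerate}
\end{thm}

This comes from a statement about the coniveau filtration with torsion coefficients, valid in every cohomological degree; see Theorem~\ref{coniveau}.

Our other two results show that ``finite'' cannot be replaced by ``zero''. The first one concerns the modified diagonal of Gross and Schoen \cite{GS}, and it determines the whole torsion subgroup in a case where it does not vanish.

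\begin{thm}\label{cube}
Let $E$ be a complex elliptic curve without complex multiplication. The modified diagonal $\Delta$ has order $2$ in $\Griff^2(E^3)$. If $j(E)$ is transcendental, then
\[\Griff^2(E^3)_{\tors}=\Z/2\cdot\Delta.\]
\end{thm}

A Picard curve is a smooth plane quartic with affine equation $y^3=f(x)$. Beauville and Schoen \cite{BeauvilleSchoen} proved that the Ceresa cycle of the curve $y^3=x^4+x$ is torsion modulo algebraic equivalence, and Laga and Shnidman \cite{LS} extended this to all Picard curves. Both arguments use rational coefficients and do not give the order of the class.

\begin{thm}\label{picard}
Let $C$ be a complex Picard curve with Jacobian $J$. The class of the Ceresa cycle in $\Griff^2(J)$ is killed by $3$. For the curve $y^3=x^4+x$, it has order exactly $3$.
\end{thm}

\begin{rem}
(a) Finiteness of $\Griff^2(-)_{\tors}$ passes from $Y$ to $X$ whenever there is a dominant generically finite rational map $Y\dashrightarrow X$. Indeed, $\Griff^2$ is a birational invariant, the kernel of the pull-back is killed by the degree $n$ of the map, and $\Griff^2(X)[n]$ is finite. Thus Theorem~\ref{main} also applies to Kummer threefolds, for example.

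(b) Abelian varieties of CM type satisfy the Mumford--Tate conjecture. The generalized Hodge conjecture for them is announced in \cite{OpenAI}, and this would place them in case (c). We do not use that result.
\end{rem}

Let us describe the proofs. By Merkurjev and Suslin, torsion cycles of codimension $2$ correspond to classes in $H^3(A,\Q/\Z)$ which die in the function field. Following Bloch and Esnault, we test such a class by writing it as a sum of symbols and taking logarithmic differentials at a $p$-adic place. We keep these differentials modulo $p^n$ on an integral model, instead of restricting them to the special fibre. They are then computed by the Hodge--Tate map, a description which goes back to Coleman \cite{Coleman} in the case of good reduction. The resulting constraint (Proposition~\ref{key}) holds at every prime and for every type of semistable reduction. We combine the constraints at all places above $p$ by means of theorems of Deligne and Blasius on Hodge classes. Uniformity in $p$ comes from a bound of Fargues on the Hodge--Tate map and from the integral Mumford--Tate theorem of Cadoret and Moonen.

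The lower bounds in Theorems~\ref{cube} and~\ref{picard} are topological. In both cases we replace the cycle by a sum of translated real subtori and integrate over an explicit chain.

\medskip

Our argument does not give a bound independent of $A$.

\begin{q}
Is the order of $\Griff^2(A)_{\tors}$ bounded as $A$ ranges over the complex abelian threefolds? Can it be divisible by a prime $p\geq 5$?
\end{q}

Section~\ref{sec-ht} contains the local result. Theorems~\ref{main}, \ref{cube} and~\ref{picard} are proved in Sections~\ref{sec-main}, \ref{sec-cube} and~\ref{sec-picard}, respectively.

\subsection*{Notation}
We write $G_k$ for the absolute Galois group of a field $k$. For an abelian group $M$, we write $M[n]$ for its $n$-torsion and $M_{\tors}$ for its torsion subgroup. Over $\C$ we ignore Tate twists when they play no role.

Let $A$ be an abelian variety over an algebraically closed field of characteristic zero, with function field $F$. We denote by $N^1H^i(A,M)$ the subgroup of classes which vanish on a dense open subset. For torsion coefficients, it does not change under extension of algebraically closed fields. The integral cohomology of $A$ is torsion-free, and $H^i(F,\Z/n)\to H^i(F,\Q/\Z)$ is injective by the norm residue theorem \cite{Voevodsky}. Therefore
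\begin{equation}\label{eq-torsion}
N^1H^i(A,\Q/\Z)[n]=N^1H^i(A,\Z/n).
\end{equation}

We say that a complex abelian variety satisfies the Mumford--Tate conjecture if a model over a finitely generated subfield of $\C$ does. This does not depend on the model, nor on the prime $\ell$ \cite[Theorem 4.3]{LP}.

\section{Coniveau and the Hodge--Tate map}\label{sec-ht}

Let $L$ be a finite extension of $\Q_p$, let $\C_p$ be the completion of $\ov L$, and let $A$ be an abelian variety over $L$ with semistable reduction. Let $\mc A$ be the identity component of its N\'eron model, let $\uo_0$ be the $\mc O_L$-module of invariant differentials on $\mc A$, and set $\uo\coloneqq\uo_0\otimes\mc O_{\C_p}$.

The $p$-adic completion $\mc G$ of $\mc A$ is an extension of a formal abelian scheme by a formal torus, and its generic fibre is an open subgroup of the rigid analytic group attached to $A$. Multiplication by $p^n$ on $\mc G$ is finite and faithfully flat, and the module of invariant differentials of $\mc G[p^n]$ is $\uo_0/p^n$.

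A class $x\in H^1(A_{\ov L},\mu_{p^n})$ is the push-out of the covering $[p^n]\colon A\to A$ along a character $A[p^n](\ov L)\to\mu_{p^n}(\ov L)$. The restriction of this character to $\mc G[p^n](\ov L)$ is an $\ov L$-point of the Cartier dual of $\mc G[p^n]$. Hence it extends to a homomorphism $x\colon\mc G[p^n]\to\mu_{p^n}$ over $\mc O_{\ov L}$. We set
\[h(x)\coloneqq x^*(dT/T)\in\uo/p^n.\]
In the limit we obtain $G_L$-equivariant maps
\[h\colon H^1(A_{\ov L},\Z_p(1))\to\uo,\qquad h_i\coloneqq\Lambda^ih\colon H^i(A_{\ov L},\Z_p(i))\to\Lambda^i\uo.\]
The map $h$ is the composition of a surjection onto the Tate module of the dual of $\mc G[p^\infty]$ with the Hodge--Tate map of that $p$-divisible group. Consequently:
\begin{enumerate}
\item[(HT1)] $h\otimes\C_p$ is surjective, by Tate \cite[\S 4]{Tate};
\item[(HT2)] if $p$ is odd, the cokernel of $h\otimes\mc O_{\C_p}$ is killed by $p^{1/(p-1)}$, by Fargues \cite[Th\'eor\`eme 2]{Fargues}.
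\end{enumerate}

\begin{prop}\label{key}
For all $i,n\geq 1$, the map $h_i\colon H^i(A_{\ov L},\mu_{p^n}^{\otimes i})\to\Lambda^i\uo/p^n$ vanishes on $N^1H^i(A_{\ov L},\mu_{p^n}^{\otimes i})$.
\end{prop}

\begin{proof}
Let $F\coloneqq\ov L(A)$, and let $R\subset F$ be the local ring of $\mc A\otimes\mc O_{\ov L}$ at the generic point of the special fibre. Since $\mc A$ is smooth, $R$ is the union, over the finite extensions $L'/L$, of discrete valuation rings whose uniformizers can be taken in $L'$. Thus $F^\times=\ov L^\times\cdot R^\times$. It follows that $\dlog f$ belongs to the free $R$-module
\[\Omega\coloneqq\Omega^1_{R/\mc O_{\ov L}}=\uo_0\otimes R\subset\Omega^1_{F/\ov L}\]
for every $f\in F^\times$. So the usual map $\dlog\colon K_i^M(F)\to\Omega^i_{F/\ov L}$ takes values in $\Lambda^i\Omega$. Using the norm residue theorem, we obtain a composition
\begin{equation}\label{eq-dlog}
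H^i(A_{\ov L},\mu_{p^n}^{\otimes i})\to H^i(F,\mu_{p^n}^{\otimes i})\simeq K^M_i(F)/p^n\xrightarrow{\dlog}\Lambda^i\Omega/p^n
\end{equation}
which kills $N^1$. As $R$ is faithfully flat over $\mc O_{\ov L}$, the map $\Lambda^i\uo/p^n\to\Lambda^i\Omega/p^n$ is injective. It is therefore enough to identify \eqref{eq-dlog} with $h_i$. Both maps are multiplicative and the cohomology of $A_{\ov L}$ is generated in degree one, so we may assume that $i=1$.

Let $x\in H^1(A_{\ov L},\mu_{p^n})$. We are free to replace $L$ by a finite extension. We may thus suppose that $x$ is defined over $L$, and that its torsor is given at the generic point by a function $f\in L(A)\cap R^\times$.

The push-out of $[p^n]\colon\mc G\to\mc G$ along $x\colon\mc G[p^n]\to\mu_{p^n}$ is a $\mu_{p^n}$-torsor on $\mc G$, whose generic fibre is the restriction of the torsor $x$. Over a small affine open $\mc U=\operatorname{Spf}B$ of $\mc G$, it is given by a unit $f'\in B^\times$. After shrinking $\mc U$, we have $f\in B^\times$, and $f/f'$ is a $p^n$-th power in $B[1/p]$. Since $B$ is normal, it is a $p^n$-th power in $B^\times$. Hence $\dlog f\equiv\dlog f'\pmod{p^n}$.

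By construction of the torsor, there is a unit $u$ on $[p^n]^{-1}\mc U$ such that
\[u^{p^n}=[p^n]^*f',\qquad u(a+t)=x(t)u(a)\quad\text{for }t\in\mc G[p^n].\]
Choose a basis $(\omega_j)$ of $\uo_0$ and write $\dlog f'=\sum b_j\omega_j$, with $b_j\in B$. We have $[p^n]^*\omega_j=p^n\omega_j$, and the differentials on $\mc G$ have no $p$-torsion. The first equation thus gives
\[\dlog u=\sum_j[p^n]^*(b_j)\,\omega_j.\]
The sheaf of relative differentials of $[p^n]$ is $(\uo_0/p^n)\otimes\mc O_{\mc G}$. The second equation says that the image of $\dlog u$ in this sheaf is the invariant form $x^*(dT/T)$. Writing $h(x)=\sum c_j\omega_j$ with constants $c_j$, we get $[p^n]^*(b_j)\equiv c_j\pmod{p^n}$. By faithful flatness, $b_j\equiv c_j\pmod{p^n}$. This proves that $\dlog f\equiv h(x)$.
\end{proof}

\begin{cor}\label{weights}
Let $i\geq 1$, and let $W\subset H^i(A_{\ov L},\Z_p)$ be a $G_L$-stable submodule. Assume one of the following:
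\begin{enumerate}
\item[(a)] for every $n$, the image of $W$ in $H^i(A_{\ov L},\Z/p^n)$ lies in $N^1$;
\item[(b)] $p>i+1$, $W$ is a direct summand as a $G_L$-module, and the image of $W$ in $H^i(A_{\ov L},\Z/p)$ lies in $N^1$.
\end{enumerate}
Then $\Fil^iD_{\dR}(W\otimes\Q_p)=0$.
\end{cor}

\begin{proof}
Consider the Hodge--Tate decomposition
\[H^i(A_{\ov L},\Q_p(i))\otimes\C_p\simeq\bigoplus_{j=0}^iH^j(A,\Omega^{i-j})\otimes_L\C_p(j).\]
By (HT1), $h_i\otimes\C_p$ is an equivariant surjection onto $\Lambda^i\uo[1/p]=H^0(A,\Omega^i)\otimes_L\C_p$. It kills the summands with $j>0$, because $\C_p(-j)^{G_L}=0$. By dimension, it is then injective on the summand with $j=0$. It therefore suffices to prove that $h_i(W(i))=0$.

In case (a), this follows at once from Proposition~\ref{key}.

In case (b), let $e$ be an equivariant projector onto $W$. It preserves the Hodge--Tate decomposition, so it induces a projector $\ov e$ of the quotient $\Lambda^i\uo[1/p]$. Let $M$ be the $\mc O_{\C_p}$-span of the image of $h_i$. By (HT2) and Proposition~\ref{key},
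\[p^{i/(p-1)}\Lambda^i\uo\subset M,\qquad \ov eM\subset p\Lambda^i\uo.\]
Hence $\ov e(\Lambda^i\uo)\subset p^{1-i/(p-1)}\Lambda^i\uo$. The exponent is positive, so the powers of $\ov e$ tend to zero. As $\ov e$ is idempotent, it is zero.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}

We begin with the standard cohomological description of the group under study. For a complex abelian variety $A$, set
\[N(A)\coloneqq H^3(A,\Z)\cap N^1H^3(A,\Q).\]

\begin{lem}\label{griff}
The Abel--Jacobi map induces an isomorphism
\[\Griff^2(A)_{\tors}\xrightarrow{\sim}N^1H^3(A,\Q/\Z)/(N(A)\otimes\Q/\Z).\]
\end{lem}

\begin{proof}
The group $CH^2(A)_{\alg}$ is divisible and $H^4(A,\Z)$ is torsion-free. Hence $\Griff^2(A)_{\tors}$ is the quotient of $CH^2(A)_{\tors}$ by the torsion subgroup of $CH^2(A)_{\alg}$. On torsion, the Abel--Jacobi map agrees with Bloch's map \cite[Proposition 3.7]{Bloch}, and so it is an isomorphism from $CH^2(A)_{\tors}$ onto $N^1H^3(A,\Q/\Z)$ by \cite[\S 18]{MS}. The image of $CH^2(A)_{\alg}$ is the subtorus $N(A)\otimes\R/\Z$ of the intermediate Jacobian. By \cite[Theorem 10.3]{Murre}, the torsion of $CH^2(A)_{\alg}$ maps onto the torsion of this subtorus.
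\end{proof}

For $i\geq 1$, let $\NH^i\subset H^i(A,\Z)$ be the lattice of integral classes in the largest sub-Hodge structure of $H^i(A,\Q)$ with $h^{i,0}=0$.

\begin{thm}\label{coniveau}
Let $A$ be a complex abelian variety satisfying the Mumford--Tate conjecture. For every $i\geq 1$, the image of
\[N^1H^i(A,\Q/\Z)\to (H^i(A,\Z)/\NH^i)\otimes\Q/\Z\]
is finite.
\end{thm}

\begin{proof}
\emph{Step 1: reduction to number fields.} Choose a model of $A$ over a finitely generated subfield of $\C$, and spread it out to an abelian scheme over a smooth geometrically connected variety $S$ over a number field. By a theorem of Serre \cite[Proposition 1.3]{Noot}, there is a closed point $s\in S$ such that $A_s$ and $A$ have the same $\ell$-adic monodromy group. Identify their singular cohomology groups by parallel transport along a path in $S(\C)$.

Hodge tensors on either fibre are fixed by an open subgroup of the corresponding Galois group \cite{Deligne}. They are thus fixed by a subgroup of finite index of the geometric monodromy group. By the theorem of the fixed part, they remain Hodge on the other fibre. Hence $A$ and $A_s$ have the same Mumford--Tate group and the same sub-Hodge structures, with the same Hodge numbers. In particular they have the same lattice $\NH^i$, and $A_s$ satisfies the Mumford--Tate conjecture.

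Specialization sends $N^1H^i(A,\Z/n)$ into $N^1H^i(A_s,\Z/n)$, because the Galois cohomology of the residue field of a complete discretely valued field injects into that of the field. A specialization isomorphism differs from parallel transport by an element of the geometric \'etale fundamental group of $S$, and this group preserves $N^1H^i(A,\Z/n)$. So we may replace $A$ by $A_s$.

From now on $A$ is defined over a number field $k\subset\C$. Let $G$ be its Mumford--Tate group, and let $D$ be the algebra of endomorphisms of the Hodge structure $H^i(A,\Q)$. We enlarge $k$ so that $A$ has semistable reduction everywhere, all elements of $D$ are absolute Hodge classes defined over $k$, and $G_k$ acts on $p$-adic cohomology through $G(\Q_p)$ for all $p$; see \cite{Deligne}.

\smallskip
\emph{Step 2: if $W\subset H^i(A,\Q_p)$ is $G_k$-stable and $\Fil^iD_{\dR}(W|_{G_{k_v}})=0$ for all places $v\mid p$, then $W\subset\NH^i\otimes\Q_p$.}

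By the Mumford--Tate conjecture, $W$ is stable under the reductive group $G_{\Q_p}$. Hence $W$ is the image of an idempotent $e\in D\otimes\Q_p$. The algebra $D$ acts $k$-linearly on $H^i_{\dR}(A/k)$ and preserves the Hodge filtration. By Blasius \cite[Theorem 0.3]{Blasius}, the $p$-adic comparison isomorphisms are compatible with Hodge classes, hence $D$-linear. The hypothesis therefore says that $e$ acts as zero on
\[\bigoplus_{v\mid p}H^0(A,\Omega^i_{A/k})\otimes_kk_v=H^0(A,\Omega^i_{A/k})\otimes_\Q\Q_p.\]
So $e\in I\otimes\Q_p$, where $I\subset D$ is the annihilator of $H^0(A,\Omega^i_{A/k})$. The image of any element of $I$ is a sub-Hodge structure with $h^{i,0}=0$, and the assertion follows.

\smallskip
\emph{Step 3: for every $p$, the $p$-primary part of the image is finite.}

Set $M_p\coloneqq N^1H^i(A,\Q_p/\Z_p)$. This is a $G_k$-stable group of cofinite type. Its maximal divisible subgroup has finite index, and equals $W\otimes\Q_p/\Z_p$ for a saturated $G_k$-stable submodule $W\subset H^i(A,\Z_p)$. By \eqref{eq-torsion}, Corollary~\ref{weights}(a) applies to $W$ at every place above $p$. Step 2 gives $W\subset\NH^i\otimes\Z_p$.

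\smallskip
\emph{Step 4: for almost all $p$, the $p$-primary part of the image is zero.}

Let $B\subset\End(H^i(A,\Q))$ be the $\Q$-span of the image of $G(\Q)$, and let $\mc B\coloneqq B\cap\End(H^i(A,\Z))$. The group $G$ is connected reductive and $G(\Q)$ is Zariski dense in it, so $B$ is semisimple. The subspace $\NH^i\otimes\Q$ is a sum of isotypic components. Hence it is the kernel of a central idempotent $\epsilon\in B$.

Let $G(\Z_p)$ be the stabilizer of $H^1(A,\Z_p)$ in $G(\Q_p)$. Cadoret and Moonen \cite[Theorem A]{CM} prove that, under the Mumford--Tate conjecture, the index of the image of $G_k$ in $G(\Z_p)$ is bounded independently of $p$. So there is an integer $m\geq 1$ such that, for all $p$, this image contains all $m$-th powers in $G(\Z_p)$. The $m$-th power map of $G$ is dominant, so we can find $g_1,\dots,g_r\in G(\Q)$ such that $g_1^m,\dots,g_r^m$ span $B$. For almost all $p$, the $g_j$ lie in $G(\Z_p)$ and the $g_j^m$ span $\mc B\otimes\Z_p$. Excluding finitely many primes, we may therefore assume that:
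\begin{enumerate}
\item[(i)] the $\Z_p$-span of the image of $G_k$ in $\End(H^i(A,\Z_p))$ is $\mc B\otimes\Z_p$;
\item[(ii)] $\mc B\otimes\Z_p$ contains $\epsilon$, and it is a product of matrix algebras over unramified extensions of $\Z_p$;
\item[(iii)] $p>i+1$.
\end{enumerate}

By (i) and (ii), $\epsilon M_p\subset M_p$, and $\epsilon M_p$ is isomorphic to the image of $M_p$ under consideration. Suppose that it is non-zero. Then $(\epsilon M_p)[p]$ is a non-zero $\mc B$-submodule of $\epsilon H^i(A,\Z/p)$. By (ii) and Morita equivalence, it is the reduction of a direct summand $W$ of the $\mc B\otimes\Z_p$-module $\epsilon H^i(A,\Z_p)$. By \eqref{eq-torsion} and (iii), Corollary~\ref{weights}(b) applies to $W$ at every place above $p$. Step 2 now gives $\epsilon W=0$. Since $\epsilon$ is the identity on $W\neq 0$, this is a contradiction.
\end{proof}

The generalized Hodge conjecture for abelian threefolds follows from the work of Moonen--Zarhin and Markman. We include the deduction.

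\begin{lem}\label{ghc}
If $A$ is a complex abelian threefold, then $N(A)=\NH^3$.
\end{lem}

\begin{proof}
The inclusion $N(A)\subset\NH^3$ always holds. Let $U\subset H^3(A,\Q)$ be an irreducible sub-Hodge structure with $h^{3,0}=0$. We must show that $U$ is supported on a divisor.

By \cite[Theorem 0.1]{MZ}, the Hodge group $G$ of $A$ is the centralizer of $\End(A)$ in the symplectic group, and the Hodge ring of every power of $A$ is generated by divisor classes. Simple factors of Albert type III do not occur in dimension at most $3$. So $G_\C$ is a product of symplectic and general linear groups, acting on $H^1(A,\C)$ by copies of their standard representations and of the duals of these. For a maximal $\Q$-torus of $G$, the weights of $H^1(A,\C)$ are thus $\pm\varepsilon_1,\dots,\pm\varepsilon_r$, where the $\varepsilon_j$ form a basis of the character group. The weights of $H^3(A,\C)$ have $\ell^1$-norm $1$ or $3$.

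The cocharacter with weight $1$ on $H^{1,0}$ and $-1$ on $H^{0,1}$ is conjugate to a vector in $\{\pm1\}^r$. Let $\Sigma$ be the orbit of this vector under the Weyl group and $G_\Q$. Since $h^{3,0}(U)=0$, no weight of $U$ pairs to $3$ with an element of $\Sigma$.

We claim that $\Sigma=\{\pm1\}^r$ unless $A$ is simple of type IV. The Weyl group of a symplectic factor changes the signs of its own coordinates independently, so only the simple factors of $A$ of type IV matter. Up to isogeny and repetitions, there are two possibilities. Either they are at most three elliptic curves with distinct CM fields, and such fields are linearly disjoint. Or they consist of a simple CM surface and at most one CM elliptic curve. In that case, the Galois closure of the quartic field contains no imaginary quadratic field, and its Galois group is transitive on the four CM types. This proves the claim.

If $A$ is simple of type IV, then $r=3$. Either $\End(A)\otimes\Q$ is imaginary quadratic, acting with signature $(2,1)$, and then $G_\C=\mathrm{GL}_3$ and $|\Sigma|=6$. Or it is a sextic CM field, $G$ is a torus, and $|\Sigma|$ is the degree of the reflex field, which is $6$ or $8$. When $|\Sigma|=6$, the two missing sign vectors, regarded as weights of $H^3(A,\C)$, correspond to two $G$-stable lines. Their sum is defined over $\Q$.

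It follows that if $U$ has a weight of norm $3$, then $U$ is this sub-Hodge structure of rank $2$, so that $U\simeq H^1(A',\Q)(-1)$ for an elliptic curve $A'$. Otherwise every irreducible constituent of $U_\C$ has highest weight of the form $\pm\varepsilon_j$ and so occurs in $H^1(A,\C)$. Then $U$ is a quotient of $H^1(A',\Q)(-1)$ with $A'=A$.

In both cases, $U$ is the image of a morphism of Hodge structures $H^1(A',\Q)(-1)\to H^3(A,\Q)$. This morphism is algebraic: for $A'=A$ by \cite{MZ}, and for $A'$ an elliptic curve by the Hodge conjecture for abelian fourfolds \cite{Markman}. As $H^1(A',\Q)$ is the image of the first cohomology of a curve under an algebraic correspondence, $U$ is supported on a divisor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (c) we have $N(A)=\NH^3$, and the result follows from Lemma~\ref{griff} and Theorem~\ref{coniveau}.

The Mumford--Tate conjecture is known for abelian varieties of dimension at most $3$ and for their products; see \cite{Lombardo,Commelin} and the references there. Thus (a) follows from (c) and Lemma~\ref{ghc}. For a product of elliptic curves, each K\"unneth summand of $H^3$ is pulled back from a product of at most three factors, and $H^3$ of an abelian surface is supported on a divisor. So (b) also follows from (c) and Lemma~\ref{ghc}.
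\end{proof}

\section{Proof of Theorem \ref{cube}}\label{sec-cube}

Let $A=E^3$ and $H=H^1(E,\Z)$. For a non-empty subset $I\subset\{1,2,3\}$, let $\Delta_I$ be the image of the map $E\to A$ whose $j$-th component is the identity for $j\in I$ and zero otherwise. The modified diagonal is
\[\Delta\coloneqq\sum_I(-1)^{3-|I|}\Delta_I.\]
It is torsion in $CH^2(A)$ by \cite[\S 4]{GS}.

Projection onto the K\"unneth summand $H^{\otimes3}$, followed by multiplication, gives a surjection
\[P\colon H^3(A,\Z)\to\Sym^3H.\]
We regard $\Sym^3H$ as the group of integral binary cubic forms on $H_1(E,\Z)$. The kernel of $P$ is generated by products of divisor classes with classes of degree one. Since $E$ has no complex multiplication, the Hodge structure $\Sym^3H_\Q$ is irreducible, and it has $h^{3,0}=1$. Therefore $\ker P=N(A)$. By Lemma~\ref{griff}, we obtain an embedding
\begin{equation}\label{eq-cubic}
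\Griff^2(A)_{\tors}\hookrightarrow\Sym^3H\otimes\Q/\Z.
\end{equation}

Fix a basis $a,b$ of $H_1(E,\Z)$, and use the same letters for the Poincar\'e dual basis of $H$.

\begin{lem}\label{diagonal}
The image of $\Delta$ under \eqref{eq-cubic} is $\frac12(a^2b+ab^2)$.
\end{lem}

\begin{proof}
We view the intermediate Jacobian as $\Lambda^3H_1(A,\Z)\otimes\R/\Z$. A $3$-chain defines a point of it by integration of translation-invariant forms.

For $x,y\in H_1(A,\Z)$, let $[x,y]$ be the $2$-cycle $(\R/\Z)^2\to A$ given by $(s,t)\mapsto sx+ty$. Up to sign, the cycle $[x+x',y]-[x,y]-[x',y]$ is the boundary of the product of the triangle with vertices $0,x,x+x'$ and the circle $\R y/\Z y$. This chain defines the point $\frac12x\wedge x'\wedge y$. The same holds in the second variable.

Let $a_j,b_j$ be the copies of $a,b$ in the $j$-th factor, and set $a_I=\sum_{j\in I}a_j$ and $b_I=\sum_{j\in I}b_j$. Then $\Delta_I=[a_I,b_I]$. By the above, $\Delta_I-\sum_{j,k\in I}[a_j,b_k]$ bounds a chain which defines the point
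\[\frac12\sum_{j<k\in I}\bigl(a_j\wedge a_k\wedge b_I+a_I\wedge b_j\wedge b_k\bigr).\]
In the alternating sum over $I$, all terms involving at most two indices cancel, including all the cycles $[a_j,b_k]$. Omitting wedge signs, the Abel--Jacobi invariant of $\Delta$ is thus
\[\tfrac12(a_1a_2b_3+a_1b_2a_3+b_1a_2a_3+a_1b_2b_3+b_1a_2b_3+b_1b_2a_3).\]
Its image under $P$ is $\frac32(a^2b+ab^2)=\frac12(a^2b+ab^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cube}]
The first assertion follows from Lemma~\ref{diagonal}.

Assume that $j(E)$ is transcendental, and let $x\in N^1H^3(A,\Z/p^n)$. Choose an isomorphism $\C\simeq\ov\Q_p$ under which $j(E)$ has negative valuation. Then $E$ descends to a Tate curve over a finite extension of $\Q_p$, and the formal group $\mc G$ of Section~\ref{sec-ht} is the $p$-adic completion of $\mathbb{G}_m^3$. Let $u$ be a generator of $\mu_{p^n}\subset E[p^n]$, and use it to identify $\Z/p^n$ with $\mu_{p^n}$. For the curve $E$, the map $h$ sends $y\in H/p^n$ to $y(u)\,dT/T$. Hence
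\[h_3(x)=P(x)(u)\,\frac{dT_1}{T_1}\wedge\frac{dT_2}{T_2}\wedge\frac{dT_3}{T_3},\]
and Proposition~\ref{key} gives $P(x)(u)=0$.

The Galois group of $\Q(j(E))$ preserves $N^1H^3(A,\Z/p^n)$, and it acts transitively on the points of order $p^n$ of $E$, taken up to sign. So $P(x)$ vanishes at all these points. We conclude that every cubic form $c_0a^3+c_1a^2b+c_2ab^2+c_3b^3$ in the image of \eqref{eq-cubic} vanishes at all primitive vectors of $H_1(E,\Z)$. Evaluating at $(1,0)$, $(0,1)$ and $(1,\pm1)$, we get $c_0=c_3=0$ and $c_1=c_2=-c_2$. Thus the image has order at most $2$, and it is generated by $\Delta$.
\end{proof}

\section{Proof of Theorem \ref{picard}}\label{sec-picard}

Let $C$ be the Picard curve $y^3=f(x)$, and let $\iota\colon C\to J$ be the Abel--Jacobi embedding based at the point $\infty$. Set
\[\omega=e^{2\pi i/3},\qquad \mc O=\Z[\omega],\qquad K=\Q(\omega),\qquad\delta=\omega-\ov\omega.\]
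The automorphism $\sigma(x,y)=(x,\omega y)$ has eigenvalues $\omega,\omega,\ov\omega$ on holomorphic differentials. We make $H\coloneqq H^1(C,\Z)$ into an $\mc O$-module by letting $\omega$ act as $\sigma^*$.

The Abel--Jacobi invariant of the Ceresa cycle $\iota(C)-(-1)_*\iota(C)$ is the character
\[\nu\colon H^3(J,\Z)\to\R/\Z,\qquad \nu(\varphi)=\int_\Gamma\varphi,\]
where $\Gamma$ is a chain bounding the cycle and $\varphi$ is viewed as a translation-invariant form. Let $\mc T\subset H^3(J,\Z)$ be the orthogonal complement of $N(J)$. By Lemma~\ref{ghc}, $\mc T_\Q$ is the smallest sub-Hodge structure whose complexification contains $H^{3,0}$. The Ceresa class is torsion in $\Griff^2(J)$ by \cite[Theorem C]{LS}. By Lemma~\ref{griff}, its order is therefore the order of $\nu|_{\mc T}$.

We first compute $\nu$ on a larger lattice. In $\P^1=C/\sigma$, choose two disjoint discs which avoid $\infty$ and contain two roots of $f$ each. The preimage of each boundary is a $\sigma$-stable separating circle in $C$. Collapsing the two circles produces a chain of three tori. Call the outer ones $T_1,T_2$ and the middle one $T_3$. On each torus $\sigma$ has three fixed points, and it is conjugate to a linear rotation. The rotation is by $\omega$ on $T_1$ and $T_2$, as one sees at the roots of $f$, and by $\ov\omega$ on $T_3$, as one sees at $\infty$. With $\infty$ as the origin of $T_3$, the two nodes are the non-zero fixed points $\pm c$ of $T_3$.

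We have $H=\bigoplus H^1(T_j,\Z)$. Let $e_j$ be an $\mc O$-generator of $H^1(T_j,\Z)$, and write $e_j=z_j+\ov z_j$, where $\sigma^*z_j=\omega z_j$. Since $e_j\wedge\sigma^*e_j=-\delta z_j\ov z_j$, the orientation classes of the tori are
\[\theta_1=\delta z_1\ov z_1,\qquad\theta_2=\delta z_2\ov z_2,\qquad\theta_3=-\delta z_3\ov z_3.\]
We identify $H\otimes_{\mc O}\C$ with the $\omega$-eigenspace of $H^1(C,\C)$ by $e_j\mapsto z_j$. The Hermitian form $\delta\int_Cv\wedge\ov w$ then has matrix $\operatorname{diag}(1,1,-1)$ in the basis $(e_j)$.

For $v$ in this eigenspace, let $v^*$ be the contraction of $\ov z_1\ov z_2\ov z_3$ with the linear form $\delta\int_Cv\wedge(-)$. Thus
\[z_1^*=\ov z_2\ov z_3,\qquad z_2^*=\ov z_3\ov z_1,\qquad z_3^*=-\ov z_1\ov z_2.\]
For a symmetric tensor $t=\sum t_{jk}\,e_j\otimes e_k$ with $t_{jk}\in K$, define
\[\psi(t)\coloneqq\delta\sum_{j,k}t_{jk}\,z_j\wedge z_k^*,\qquad\varphi(t)\coloneqq\psi(t)+\ov{\psi(t)}\in H^3(J,\Q).\]
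Explicitly,
\begin{equation}\label{eq-psi}
\begin{split}
\psi(t)={}&t_{12}(\theta_2-\theta_1)\ov z_3+t_{13}(\theta_3-\theta_1)\ov z_2+t_{23}(\theta_2-\theta_3)\ov z_1\\
&+\delta\,(t_{11}z_1\ov z_2\ov z_3+t_{22}\ov z_1z_2\ov z_3-t_{33}\ov z_1\ov z_2z_3).
\end{split}
\end{equation}
The classes $\varphi(t)$ are primitive and are killed by $1+\sigma^*+\sigma^{*2}$. These two conditions define a sub-Hodge structure of $H^3(J,\Q)$ of dimension $12$, which is therefore the image of $\varphi$. Its complexification contains $H^{3,0}$, on which $\sigma^*$ acts by $\omega$. Hence $\mc T$ lies in the image of $\varphi$.

\begin{lem}\label{character}
The class $\varphi(t)$ is integral if and only if all $t_{jk}$ lie in $\mc O$ and
\begin{equation}\label{eq-trace}
t_{11}+t_{22}-t_{33}\equiv0\pmod\delta.
\end{equation}
In that case $\nu(\varphi(t))$ is killed by $3$, and it is non-zero if $t_{12}\not\equiv0\pmod\delta$.
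\end{lem}

\begin{proof}
Integrality may be checked on the K\"unneth components. The first line of \eqref{eq-psi} gives the conditions $t_{12},t_{13},t_{23}\in\mc O$.

For the second line, note that $z_j$ maps $H_1(T_j,\Z)$ onto the inverse different $\delta^{-1}\mc O$. On cycles $\gamma_j\in H_1(T_j,\Z)$ with $z_j(\gamma_j)=b_j/\delta$, the second line takes the value $-\Phi(b)/3$, where
\[\Phi(b)=t_{11}b_1\ov b_2\ov b_3+t_{22}\ov b_1b_2\ov b_3-t_{33}\ov b_1\ov b_2b_3.\]
The set of these values is stable under multiplication by $\omega$. So their traces are all integral if and only if $\Phi(b)\in\delta\mc O$ for all $b\in\mc O^3$. It is enough to take $b_j\in\{1,\omega\}$, and this yields the conditions $t_{jj}\in\mc O$ and \eqref{eq-trace}.

As a real torus with $\sigma$-action, $J=T_1\times T_2\times T_3$. The collapse gives an equivariant map $\iota'\colon C\to J$ with $\iota'(\infty)=0$, whose image is the cycle $T_3+(c+T_1)+(-c+T_2)$. The maps $\iota$ and $\iota'$ agree on $H_1$, so their difference lifts to an equivariant map $C\to H_1(J,\R)$. Scaling this lift gives an equivariant homotopy $C\times[0,1]\to J$ between them. The integral of $\varphi(t)$ over the homotopy vanishes, because $(1+\sigma^*+\sigma^{*2})\varphi(t)=0$. We may therefore compute $\nu(\varphi(t))$ with $\iota'$ in place of $\iota$.

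Let $\tilde c\in H_1(T_3,\R)$ be a lift of $c$. The cycle $\iota'(C)-(-1)_*\iota'(C)$ is the boundary of $[-\tilde c,\tilde c]\times(T_1-T_2)$. Only the first term of \eqref{eq-psi} and its conjugate contribute to the integral over this chain. We find
\[\nu(\varphi(t))=\pm4\,\xi(\tilde c),\qquad\text{where }\xi=\ov{t_{12}}\,e_3\in H^1(T_3,\Z).\]
Finally, $c$ generates the kernel of $\sigma-1$ on $T_3$. This kernel has order $3$, and its annihilator is $\delta H^1(T_3,\Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{picard}]
By Lemma~\ref{character}, we have $3\nu|_{\mc T}=0$. This is the first assertion.

Now let $f=x^4+x$. We must find $t$ such that $\varphi(t)\in\mc T$ and $t_{12}\not\equiv0\pmod\delta$. Let $\zeta=e^{2\pi i/9}$, and let $\rho$ be the isometry of $H$ induced by $(x,y)\mapsto(\omega x,\zeta y)$. Then $\rho^3=\omega$, and $H$ is a free module of rank one over $\Z[\rho]\simeq\Z[\zeta]$.

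The operator $\rho$ has three eigenlines in $H\otimes_{\mc O}\C$, and they are conjugate over $K$. One of them is the line $\C v$ of antiholomorphic classes. The class $v^*$ has type $(0,2)$, so the $\C$-linear extension of $\psi$ sends $v\otimes v$ to a generator of $H^{0,3}$.

Set $\mc S\coloneqq\varphi^{-1}(\mc T_\Q)$. Since $\sigma^*\varphi(t)=\varphi(\ov\omega t)$, this is a $K$-vector space, and $\psi$ maps $\mc S\otimes_K\C$ isomorphically onto the $\ov\omega$-eigenspace of $\mc T_\C$. Hence $\mc S\otimes_K\C$ contains $v\otimes v$, and so also its conjugates. It follows that $\mc S$ contains the lattice
\[\mc S_0\coloneqq\{t\in H\otimes_{\mc O}H\mid(\rho\otimes1)t=(1\otimes\rho)t\},\]
which is saturated of rank $3$ and consists of symmetric tensors.

We have $H/\delta\simeq\F_3[\rho]/(\rho-1)^3$. The solutions of the same equation in $(H/\delta)^{\otimes2}$ thus form a space of dimension $3$, and so all of them lift to $\mc S_0$. In $H/\delta$, the vectors
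\[w_1=e_1+e_2,\qquad w_2=e_1-e_2,\qquad w_3=e_3\]
form an orthogonal basis, and the $\pm w_j$ are the only vectors of norm $-1$. The isometry $\rho$ has order $3$ modulo $\delta$, so it permutes the $w_j$ cyclically up to signs. For $m\in\Z/3$, the tensor
\[\sum_{j+k\equiv m\ (\mathrm{mod}\ 3)}\rho^jw_1\otimes\rho^kw_1\]
is a solution. In the basis $(w_j)$ it has exactly one non-zero diagonal coefficient, at a different place for each $m$. Hence there is $t\in\mc S_0$ whose reduction has diagonal coefficients $(c_1,c_2,c_3)=(1,-1,0)$ in this basis. Returning to the basis $(e_j)$, we get
\[t_{11}+t_{22}-t_{33}\equiv-(c_1+c_2+c_3)=0,\qquad t_{12}\equiv c_1-c_2\not\equiv0\pmod\delta.\]
By Lemma~\ref{character}, the class $\varphi(t)$ lies in $\mc T$ and $\nu(\varphi(t))\neq0$. This completes the proof.
\end{proof}

\end{document}
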